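# Global solutions and modified scattering for the fractional KdV equation with small localized data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that small, smooth, localized data for $u_t+uu_x-|D|^\alpha u_x=0$ give global solutions, for every $\alpha\in(-1,1)\setminus\{0\}$. The solutions decay at the linear rate and scatter with an explicit logarithmic phase correction. No condition on the mean is imposed. This answers a question of Linares–Pilod–Saut and Klein–Saut. The proof combines the modified energy and wave packet methods, as used by Ifrim and Tataru for capillary water waves, with a new treatment of low frequencies.

## 1. Introduction

We study real solutions on the line of

$$u_t+uu_x-|D|^\alpha u_x=0,\qquad u(0)=u_0,\qquad \alpha\in(-1,1)\setminus\{0\}. \tag{1}$$

This is the standard model for weak dispersion competing with a quadratic nonlinearity. The values $\alpha=-\frac12$ and $\alpha=\frac12$ give the dispersion of gravity waves and of capillary waves in deep water. For $\alpha<0$, smooth solutions can form singularities [CCG, HT]. Linares, Pilod and Saut [LPS] and Klein and Saut [KS, §2.3] asked whether small solutions are global.

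**Previous results.** To our knowledge, the best results are the following.

* Ehrnström and Wang [EW] proved that data of size $\varepsilon$ in $H^3$ have lifespan $\gtrsim\varepsilon^{-2}$, for all $\alpha$ in (1). They noted that a global result for localized data would probably need a better understanding of low-frequency cancellations.
* Molinet, Pilod and Vento proved global well-posedness for data of any size when $\alpha>\frac67$ [MPV1], and later when $\alpha>\frac23$ [MPV2]. These results use conservation laws and give no decay.
* Saut and Wang [SW1, SW2] proved global existence and modified scattering for small localized data when $uu_x$ is replaced by the cubic term $u^2u_x$.
* For the integrable case $\alpha=1$, where solitons can emerge from small data, Ifrim and Tataru [IT3] proved almost global dispersive decay.

**Theorem.** *Let $\alpha\in(-1,1)\setminus\{0\}$. There are $N\in\mathbb N$ and $\delta,\varepsilon_0>0$, depending only on $\alpha$, with the following property. If*
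$$\varepsilon:=\|u_0\|_{H^N}+\|xu_0\|_{L^2}\le\varepsilon_0,$$
*then (1) has a unique global solution $u\in C(\mathbb R;H^N)$, and*
$$\|u(t)\|_{H^N}\lesssim\varepsilon\langle t\rangle^{\delta},\qquad \|u(t)\|_{W^{4,\infty}}\lesssim\varepsilon\langle t\rangle^{-1/2}.$$
*Moreover, there is a continuous $W:(0,\infty)\to\mathbb C$, with $|W(\rho)|\lesssim\varepsilon\langle\rho\rangle^{-6}$ and $\|W\|_2^2=\pi\|u_0\|_2^2$, such that uniformly for $t\ge1$ and $x\in\mathbb R$,*
$$u(t,x)=\mathbf 1_{x<0}\frac{2\rho^{(1-\alpha)/2}}{\sqrt{2\pi|\alpha|(1+\alpha)t}}\operatorname{Re}\Big[W(\rho)e^{-i\alpha t\rho^{1+\alpha}-ic_\alpha\rho^{2-2\alpha}|W(\rho)|^2\log t}\Big]+O(\varepsilon t^{-\frac12-\delta}).$$
*Here*
$$\rho=\Big(\frac{-x}{(1+\alpha)t}\Big)^{1/\alpha},\qquad c_\alpha=\frac1{2\pi|\alpha|(1+\alpha)}\Big(\frac1{2^{1+\alpha}-2}-\frac{\mathbf 1_{\alpha>0}}{1+\alpha}\Big).$$

Global existence is new for $-1<\alpha\le\frac23$, $\alpha\neq0$. The decay and the asymptotics are new in the whole range. The theorem fails at $\alpha=0$, where shocks form, and at $\alpha=-1$ the linear flow does not disperse. We do not optimize $N$, and we do not treat data without localization.

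**Method.** We follow the scheme of Ifrim and Tataru [IT1]: cubic modified energies (introduced in [HITW]), one vector field, and testing by wave packets (introduced in [IT2]). Nonlinear versions of the vector field appear in [HN, IT3]. Division by differences of group velocities is the space resonance idea of [GMS].

The obstacle in (1) is that the normal form is singular at frequency zero, while waves of opposite frequencies feed a mean flow at that frequency. Three observations overcome this.

1. After a quadratic correction, the vector field applied to $u$ solves an equation whose modified energy has no singularity at low frequencies of the unknown (§3, §6).
2. The resulting errors carry a factor $t$, but parity forces them to be null forms (§5).
3. The vector field bound determines the mean flow and the second harmonic by an elliptic equation. The asymptotic equation then follows without any further normal form (§7).

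## 2. Setup

### Notation

Put $a=1+\alpha$, $\gamma=|\alpha|$, $\theta=\frac{1-\alpha}2$, and
$$\sigma=\frac{\min(a,\gamma,\theta)}{100},\quad\beta=\frac14-\sigma,\quad s=\frac12-4\sigma,\quad\kappa=\frac{\sigma\gamma}{10},\quad\delta=\frac\kappa{100},\quad N=\Big\lceil\frac{100}\delta\Big\rceil,\quad \ell=t^{-1/2}.$$
Implicit constants depend only on $\alpha$. We set $\hat f(\xi)=\int e^{-ix\xi}f\,dx$. For dyadic $\lambda$, the functions $f_\lambda$, $f_{\sim\lambda}$, $f_{\lesssim\lambda}$ are smooth frequency projections. The cutoff $\varphi$ is smooth and even, equals $1$ on $[-1,1]$, and is supported in $[-2,2]$. Let
$$\omega(\xi)=\xi|\xi|^\alpha,\qquad P=\partial_t-i\omega(D),\qquad L=e^{it\omega(D)}xe^{-it\omega(D)}=x+t\omega'(D).$$
Then (1) reads $Pu=-uu_x$, and $[P,L]=0$. Define
$$T_m(f_1,\dots,f_n)=(2\pi)^{-n}\int e^{ix(\xi_1+\dots+\xi_n)}m(\xi_1,\dots,\xi_n)\prod_j\hat f_j(\xi_j)\,d\xi_j .$$
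We write $\omega_j'=\omega'(\xi_j)$ and $\partial_j=\partial_{\xi_j}$. For bilinear symbols we put
$$\xi=\xi_1+\xi_2,\qquad\eta=\xi_2-\xi_1,\qquad\Omega=\omega(\xi_1)+\omega(\xi_2)-\omega(\xi).$$
"Even" and "odd" refer to changing the sign of all variables at once.

Let $L_i$ denote $L$ acting on the $i$-th argument. Integration by parts in frequency gives

$$tT_{(\omega_i'-\omega_j')m}=T_m\circ(L_i-L_j)+iT_{(\partial_i-\partial_j)m}, \tag{2}$$

$$LT_m(f,f)=tT_{(\omega'(\xi)-\omega_1')m}(f,f)+T_m(Lf,f)+iT_{\partial_1m}(f,f). \tag{3}$$

For symmetric $m$, equation (1) gives

$$PT_m(u,u)=T_{\partial_tm+i\Omega m}(u,u)-T_m(u,\partial_x(u^2)). \tag{4}$$

### Symbols

A *bump of size $B$ at scale $\lambda$* is a symbol $Bm(\cdot/\lambda)$, with $m$ in a bounded subset of $C_c^\infty(\mathbb R^n\setminus0)$. A *bump on a box* is defined in the same way from $C_c^\infty(\mathbb R^n)$, with a separate scale for each variable.

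A *rough bump* of size $B$ at scale $\lambda$ is a finite sum of symbols $B\,F(\Xi/\lambda,|l(\Xi)/\lambda|^\gamma)$, $\Xi\in\mathbb R^n$. Here $l$ is a fixed linear form and $F$ lies in a bounded subset of $C_c^\infty$. The kernel $K$ of a rough bump satisfies

$$\int(1+\lambda|y|)^{\gamma/2}|K(y)|\,dy\lesssim B. \tag{5}$$

To see this, take $B=\lambda=1$. The part of $F(\Xi,|l|^\gamma)-F(\Xi,0)$ where $|l|\sim\nu$ is a bump of size $\nu^\gamma$ on a box with one side $\nu$. It contributes $O(\nu^{\gamma/2})$, which is summable over $\nu\lesssim1$.

For each of these symbols, $T_m$ is therefore a superposition of products of translates, of total mass $O(B)$. So it obeys Hölder's inequality with constant $O(B)$.

Put $\xi_3=-\xi$, so that $\Omega=\sum_{j=1}^3\omega(\xi_j)$. Since $a\ne1$, $\Omega$ vanishes only where $\xi_1\xi_2\xi_3=0$. Near the line $\xi_j=0$ and away from the origin,

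$$\Omega=\xi_j(|\xi_j|^\alpha-\Omega_j),\qquad\Omega_j>0\text{ smooth and homogeneous of degree }\alpha. \tag{6}$$

For either sign of $\alpha$, it follows that $\xi_j/\Omega$ is there a smooth function of the frequencies and of $|\xi_j|^\gamma$. The same holds for $1/(\omega_i'-\omega_j')$ near $\xi_j=0$, $\xi_i\ne0$.

Fix a smooth partition $1=\chi_0+\chi_++\chi_e$ of $\mathbb R^2\setminus0$ by even symmetric functions of degree zero, such that:

* $\chi_0=1$ near $\xi=0$, and $\chi_0$ is supported in $|\xi|\le|\eta|/1000$;
* $\chi_+=1$ near $\eta=0$, and $\chi_+$ is supported in $|\eta|\le|\xi|/1000$.

Define
$$\zeta=1-\varphi\big(|(\xi_1,\xi_2)|/\ell\big),\quad A=\frac{\eta\chi_0}2,\quad Q_0=\frac{(\omega_2'-\omega_1')A}{2\Omega},\quad Q=\zeta Q_0,\quad q=\frac a2-Q.$$
On the support of $\chi_0$, the function $\omega_2'-\omega_1'$ is a smooth multiple of $\xi$. By (6), the dyadic pieces of $Q_0$ are rough bumps of size one. Also $Q_0$ is real, even and symmetric, and

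$$Q_0|_{\xi=0}=\tfrac\alpha2\mathbf 1_{\alpha>0}. \tag{7}$$

Our weighted unknowns are
$$v=Lu-\tfrac a2tu^2,\qquad U=v+tT_Q(u,u)=Lu-tT_q(u,u).$$

### Local theory and the bootstrap

Equation (1) is locally well posed in $H^r$ for $r>\frac32$, with persistence of regularity and lifespan $\gtrsim\|u_0\|_{H^r}^{-1}$; see [LPS]. By the symmetry $(t,x)\mapsto(-t,-x)$ we consider only $t\ge0$. Until the end of §8 we assume that $u_0$ is Schwartz.

Then $Lu\in C_tH^\infty$ throughout the lifespan. Indeed, let $x_h=(e^{ihx}-1)/(ih)$ with $0<h\le1$. For $j\ge1$ we have $|\omega(\xi+h)-\omega(\xi)||\xi|^j/h\lesssim\langle\xi\rangle^{j+1}$. The usual energy estimate thus bounds $x_h\partial_x^ju$ in $L^2$ uniformly in $h$, so $xu_x\in H^\infty$, locally uniformly in time. Now use $PLu=-xuu_x-t\omega'(D)(uu_x)$.

This identity and $P(u^2/2)=u|D|^\alpha u_x-u^2u_x-|D|^\alpha(uu_x)$ give

$$Pv+uv_x=\theta u^2,\qquad v(0)=xu_0. \tag{8}$$

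We use the norms
$$\|f\|_X=\sum_\lambda(\lambda^{-2\sigma}+\lambda^4)\|f_\lambda\|_\infty,\quad\|f\|_Y=\|\min(1,|\xi|/\ell)^s\hat f\|_2,\quad\|f\|_Z=\|\langle\xi\rangle^6\hat f\|_\infty,$$
and set
$$\mathcal N(t)=t^{-\delta}\|u\|_{H^N}+t^{1/2}\|u\|_X+\|u\|_Z+t^{-\beta}\|U\|_Y.$$
Fix a large $t_0=t_0(\alpha)$. The local theory, (8) and interpolation show that $\mathcal N$ is continuous and that $\mathcal N(t_0)\lesssim\varepsilon$.

Put $\varepsilon_1=\varepsilon^{2/3}$, so that $\varepsilon_1^2\le\varepsilon$. **We assume $\mathcal N\le\varepsilon_1$ on $[t_0,t_1]$ and prove $\mathcal N\lesssim\varepsilon$ there.**

For $\lambda\gtrsim t^\delta$ the assumption gives $\|u_\lambda\|_{L^2\cap L^\infty}\lesssim\varepsilon_1(t\lambda)^{-20}$. We call terms with such a factor *negligible*, and omit them from §4 on. Sums over $\lambda\gtrsim\ell$ then have $O(\log t)$ terms.

## 3. The modified energy

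Call a symbol $k(\xi_1,\xi_2)$ *admissible* if it is real, odd, smooth off the origin and homogeneous of degree one, and if
$$k(\xi_1,0)=k(\xi_1,-\xi_1)=0,\qquad k(0,\xi_2)=\xi_2.$$
Then $k=\xi_2k_1=\xi k_2$, with $k_1,k_2$ smooth of degree zero. Splitting $V$ into $V_{\lesssim\nu}$ and the almost orthogonal pieces $V_\lambda$, $\lambda\gg\nu$, gives $\|T_{k_j}(u_\nu,V)\|_2\lesssim\|u_\nu\|_\infty\|V\|_2$. Hence

$$\|T_k(u,V)\|_2\lesssim\|u\|_X\|V_x\|_2,\qquad\|T_k(u,V)_{\lesssim\lambda}\|_2\lesssim\lambda\|u\|_X\|V\|_2. \tag{9}$$

**Lemma 1.** *Let $k$ be admissible, and let $V\in C^1_tH^\infty$ be a real solution of $PV+iT_k(u,V)=F$. There is a functional $\mathcal E=(1+O(\varepsilon_1))\|V\|_2^2$ with*
$$|\mathcal E'|\lesssim\varepsilon_1^2t^{-1}\|V\|_2^2+\|F\|_2\|V\|_2.$$

*Proof.* On the plane $\xi_1+\xi_2+\xi_3=0$ put
$$m(\xi_1,\xi_2)=\frac{k(\xi_1,\xi_2)+k(\xi_1,\xi_3)}\Omega,\qquad\Lambda(f_1,f_2,f_3)=\int T_m(f_1,f_2)f_3\,dx.$$
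The numerator vanishes on all three lines $\xi_j=0$. By (6), the piece of $m$ at scale $\lambda$ is a rough bump of size $\lambda^{-\alpha}$. Its piece where $|\xi_1|\sim\nu\ll\lambda\sim|\xi_2|$ is a bump on a box, of size $\min(\nu^{-\alpha},\lambda^{-\alpha})$. By Cauchy–Schwarz in $\lambda$,
$$|\Lambda(f,V_1,V_2)|\lesssim\|f\|_*\|V_1\|_2\|V_2\|_2,\qquad\|f\|_*:=\sum_\nu\nu^{-\alpha}\|f_\nu\|_\infty.$$
Since $|\alpha|<1$, we have $\|u\|_*\lesssim\|u\|_Z\le\varepsilon_1$ and $\|Pu\|_*\lesssim\|u\|_X^2$.

Set $\mathcal E=\|V\|_2^2+\Lambda(u,V,V)$. The cubic terms in its derivative cancel, leaving
$$\mathcal E'=2\int FV\,dx+2\Lambda(u,F,V)+\Lambda(Pu,V,V)-2i\Lambda(u,T_k(u,V),V).$$
The first three terms have been estimated. For the last, it suffices to prove
$$|\Lambda(u_\nu,T_k(u_{\nu'},V),V)|\lesssim\mu^{1-\alpha}\|u_\nu\|_\infty\|u_{\nu'}\|_\infty\|V\|_2^2,\qquad\mu=\max(\nu,\nu').$$

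Split both copies of $V$ at frequency $C\mu$. If either copy is low, all frequencies are $O(\mu)$. Write $T_k=DT_{k_2}$. The symbol $\xi_2m$, cut off to frequencies $O(\mu)$, has a kernel of mass $\lesssim\sum_{\lambda\lesssim\mu}\lambda^{1-\alpha}\lesssim\mu^{1-\alpha}$. This gives the bound.

If both copies are high, their frequencies $\xi_2,\xi_3$ have a common size $\lambda\gg\mu$. Let $\xi_0$ be the frequency of $u_{\nu'}$, so that now $\xi_0+\dots+\xi_3=0$. Since $m(\xi_1,\xi_0+\xi_3)=m(\xi_1,\xi_2)$, twice the symbol symmetrized in $\xi_2,\xi_3$ equals
$$[m(\xi_1,\xi_2+\xi_0)-m(\xi_1,\xi_2)]\,k(\xi_0,\xi_2)+m(\xi_1,\xi_2)\,[k(\xi_0,\xi_2)+k(\xi_0,\xi_3)].$$
Because $k(0,\xi_j)=\xi_j$, this is a bump on a box, of size $\mu\min(\nu^{-\alpha},\lambda^{-\alpha})\le\mu^{1-\alpha}$. Cauchy–Schwarz in $\lambda$ completes the proof. ∎

The function $V=\partial_x^Nu$ solves this equation with $F=0$ and the admissible symbol $k=\xi^{N+1}\xi_2^N/(\xi_1^{2N}+\xi_2^{2N})$. Together with conservation of the $L^2$ norm, Lemma 1 gives

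$$\|u\|_{H^N}\lesssim\varepsilon t^{C\varepsilon_1^2}\le\varepsilon t^\delta. \tag{10}$$

## 4. The mean flow and the second harmonic

The bootstrap assumption gives $\|u_{\lesssim\lambda}\|_2\lesssim\varepsilon_1\lambda^{1/2}$ and $\|u_{\lesssim\lambda}\|_\infty\lesssim\varepsilon_1\min(\lambda,\ell)$. It also gives

$$\|u_{\lesssim\ell}\|_2\|u_{\lesssim\ell}\|_\infty\lesssim\varepsilon_1^2t^{\beta-1},\qquad\sum_{\lambda\gtrsim\ell}\lambda^{-\alpha}\|u_\lambda\|_2\lesssim\varepsilon_1t^\beta, \tag{11}$$

where we used $\ell^{1/2-\alpha}=t^{1/4-\theta}$. Since $s<\frac12$,

$$\|\hat f\|_{L^1(|\xi|\lesssim\ell)}\lesssim t^{-1/4}\|f\|_Y. \tag{12}$$

Thus $U=U_2+U_\infty$, with $\|U_2\|_2\lesssim\varepsilon_1t^\beta$ and $\|U_\infty\|_\infty\lesssim\varepsilon_1t^{-\sigma}$.

Call a function *tame* if it is $O_{L^2}(\varepsilon_1t^\beta)+O_{L^\infty}(\varepsilon_1)$. Since $\|T_q(u,u)\|_\infty\lesssim\varepsilon_1^2/t$, the function $Lu$ is tame. So are $\lambda^{-1}u_{\lesssim\lambda}$ and $\lambda^{-\gamma}|D|^\gamma D^{-1}u_{\lesssim\lambda}$, by the $Z$ bound. If $f$ is tame and $\ell\lesssim\nu\lesssim t^\delta$, then uniformly in $y$,

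$$\nu^{-\alpha}\|f\,u_{\lesssim\nu}(\cdot-y)\|_2\lesssim\varepsilon_1^2\nu^{-\alpha}(t^{\beta-1/2}+\nu^{1/2})\lesssim\varepsilon_1^2t^{\beta-\sigma}. \tag{13}$$

**Lemma 2.**

(i) *We have $\|T_m(u,u)\|_2\lesssim\varepsilon_1^2t^{\beta-1}$ in each of two cases: $m$ is a rough bump of size one at scale $\ell$; or $m$ is a sum over dyadic $\lambda\gtrsim\ell$ of bumps of size one at scale $\lambda$, supported where $\big||\xi_1|-|\xi_2|\big|\gtrsim\lambda$.*

(ii) *Suppose $m$ is supported where $|\xi_1|\sim|\xi_2|$, and $|m|\lesssim|\xi|^{6\sigma-1}|\xi_1|^{-p}$ with $-1\le p\le1-\sigma$. Then $\|T_m(u,u)\|_Y\lesssim\varepsilon_1^2t^\beta$.*

*Proof.* The first case of (i) follows from (11). In the second case, divide each piece by $\omega_1'-\omega_2'$, which gives a rough bump of size $\lambda^{-\alpha}$, and apply (2). A derivative of this symbol produces a factor $\lambda^{-1}$ or $\lambda^{-\gamma}|\xi_j|^\gamma\xi_j^{-1}$. So every term has one tame argument, and (13) applies.

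In (ii), the $Z$ bound shows that the Fourier transform of $T_m(u,u)$ is $O(\varepsilon_1^2|\xi|^{6\sigma-1})$. Since $s+6\sigma>\frac12$, the $Y$ norm is $O(\varepsilon_1^2\ell^{6\sigma-1/2})$. ∎

For $j\in\{0,+\}$ define
$$e_j=\frac{\zeta\chi_jq}{\omega'(\xi)-\omega_1'},\qquad E_j=T_{e_j}(u,u),\qquad w=u-E_0-E_+.$$
The dyadic pieces of $e_j$ are rough bumps of size $\lambda^{-\alpha}$, supported where $|\xi_1|\sim|\xi_2|\sim\lambda\gtrsim\ell$. Those of $e_+$ are smooth and even, and have $|\xi|\sim\lambda$.

**Lemma 3.** *For $j\in\{0,+\}$,*

$$\|(E_j)_\lambda\|_\infty\lesssim\varepsilon_1^2t^{-1}\big(1+(\lambda+\ell)^{-\alpha}\big)\langle\lambda\rangle^{-8},\qquad\|(E_+)_\lambda\|_\infty\lesssim\varepsilon_1^2t^{-1}\lambda^{-\alpha}\langle\lambda\rangle^{-8}, \tag{14}$$

$$t^{1/2-\beta}\|E_j\|_{H^N}+\|E_j\|_Z+t^{1/2+\sigma}\|E_j\|_X\lesssim\varepsilon_1^2, \tag{15}$$

$$\|LE_j-tT_{\zeta\chi_jq}(u,u)\|_Y+\|Lw-U\|_Y\lesssim\varepsilon_1^2t^\beta. \tag{16}$$

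*Proof.* Estimate each dyadic piece by Hölder's inequality. The $L^\infty\times L^\infty$ estimate gives (14). The $L^2\times L^\infty$ estimate and (11) give the $H^N$ bound. The $L^2\times L^2$ estimate gives the $Z$ bound. Consequently
$$\|(E_j)_\lambda\|_\infty\lesssim\varepsilon_1^2\min\big(\lambda,\,t^{-1/2-10\sigma}\langle\lambda\rangle^{-7}\big),$$
which gives the $X$ bound.

For $LE_j$ use (3). The term $T_{e_j}(Lu,u)$ is bounded by (13). The term $T_{\partial_1e_j}(u,u)$ is bounded by Lemma 2(ii), because
$$|\partial_1e_j|\lesssim|\xi|^{\gamma-1}|\xi_1|^{-\alpha-\gamma}\lesssim|\xi|^{6\sigma-1}|\xi_1|^{-\alpha-6\sigma}.$$
Up to these errors, $Lw-U=tT_{(1-\zeta)q+\zeta\chi_eq}(u,u)$, and Lemma 2(i) applies. ∎

## 5. Null estimates

**Lemma 4.** *Let $m$ be an odd bump of size one at scale $\lambda$ in $n\le4$ variables, supported where $|\sum\xi_j|\le\frac12\max|\xi_j|$. Then $tT_m(f,\dots,f)$ is a finite sum of terms*
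$$T_{\tilde m}(f^\sharp,f,\dots,f),\qquad f^\sharp\in\{\lambda^{-1}DLf,\ \lambda^{-1}f\},$$
*where $\tilde m$ is a rough bump of size $\lambda^{-\alpha}$ at scale $\lambda$. On its support at least two variables have size $\sim\lambda$.*

*Proof.* Since all arguments are equal, we may assume $m$ symmetric. We claim that

$$m=\sum_{i\ne j}(\omega_i'-\omega_j')\,\xi_i\xi_j\,m_{ij}, \tag{17}$$

where $m_{ij}$ is a rough bump of size $\lambda^{-\alpha-2}$ whose only nonsmooth dependence is through $|\xi_j|^\gamma$. Rescale to $\lambda=1$. By a partition of unity, it suffices to work near a point $\xi^*$ of the support.

If two nonzero coordinates $\xi_i^*,\xi_j^*$ have different moduli, divide by $(\omega_i'-\omega_j')\xi_i\xi_j$.

Otherwise, all nonzero coordinates have the same modulus. Their sum is an integer multiple of this modulus, so the support condition forces the sum to be zero. Hence $-\xi^*$ is a permutation of $\xi^*$. Being odd and symmetric, $m$ vanishes on the ray through $\xi^*$.

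Say $\xi_1^*\ne0$. The ray is locally defined by $n-1$ independent smooth functions indexed by $j\ge2$, namely $\omega_1'-\omega_j'$ if $\xi_j^*\ne0$, and $\xi_j$ if $\xi_j^*=0$. By Taylor's formula, $m$ is a smooth combination of them. Terms of the first kind have the form (17). So do terms of the second kind, because $1/(\omega_1'-\omega_j')$ is then smooth in $\xi_1$ and $|\xi_j|^\gamma$. This proves the claim.

Now apply (2) to (17). The operator $\xi_j\partial_j$ preserves the class of $m_{ij}$, so $(\partial_i-\partial_j)(\xi_i\xi_jm_{ij})$ is a rough bump of size $\lambda^{-\alpha-1}$. The last assertion follows from the support condition. ∎

Put $\tilde u=u-E_+$ and
$$R=\varepsilon_1t^\beta+\|\min(1,|\xi|/\ell)\widehat{L\tilde u}\|_2.$$
This is finite because $e_+$ is smooth.

**Lemma 5.** *Let $n\in\{2,3\}$ and $\lambda\gtrsim\ell$. Let $m$ be an odd bump of size one at scale $\lambda$ in $n$ variables, supported where $|\sum\xi_j|\le\frac14\max|\xi_j|$. Then*
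$$t\|T_m(u,\dots,u)\|_2\lesssim\lambda^{-\alpha}\langle\lambda\rangle^{-3}R\,(\varepsilon_1t^{-1/2})^{n-1}.$$

*Proof.* We may assume that $m$ is symmetric and $\lambda\le t^\delta$. Then
$$T_m(u,\dots,u)=T_m(\tilde u,\dots,\tilde u)+nT_m(E_+,u,\dots,u)+(\text{terms with at least two factors }E_+).$$

*The first term.* Apply Lemma 4, and put $\tilde u^\sharp$ in $L^2$ and the other arguments in $L^\infty$. One of the latter has frequency $\sim\lambda$. By (15),
$$\|\tilde u^\sharp_{\lesssim\lambda}\|_2\lesssim R+\varepsilon_1\lambda^{-1/2},\qquad\|\tilde u_{\sim\lambda}\|_\infty\lesssim\varepsilon_1t^{-1/2}\min(\lambda^{2\sigma},\lambda^{-4}).$$
This suffices, since $\lambda^{2\sigma-1/2}\lesssim t^\beta$.

*The second term.* Split $e_+$ into pieces $e_{+,\nu}$ at scales $\ell\lesssim\nu\lesssim\lambda$. The resulting symbol is $m(\xi_1+\xi_2,\xi_3,\dots)e_{+,\nu}(\xi_1,\xi_2)$.

If $\nu\sim\lambda$, it is $\nu^{-\alpha}$ times a symbol as in Lemma 4, and we apply that lemma with $f=u$.

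If $\nu\ll\lambda$, then $n=3$ and $|\xi_3|\sim\lambda$. Divide by $\omega_1'-\omega_3'$ and apply (2). The quotient is a bump of size $\nu^{-\alpha}\lambda^{-\alpha}$ on a box with sides $\nu,\nu,\lambda,\lambda$.

In both cases, every term has a tame argument, a second argument $u_{\lesssim\nu}$, and $n-1$ further copies of $u$. By (13), its contribution is
$$\lesssim\lambda^{-\alpha}\varepsilon_1^2t^{\beta-\sigma}(\varepsilon_1t^{-1/2})^{n-1}.$$
The factor $t^{-\sigma}$ absorbs $\langle\lambda\rangle^3$ and the sum over $\nu$.

*The remaining terms.* One factor $E_+$ has frequency $\sim\lambda$. Bound it by (14), bound another in $L^2$ by (15), and put the last argument, if there is one, in $L^\infty$. ∎

A *mean-flow symbol* is a measurable $H(\xi,\eta)$ that is even in $\eta$, is supported where $|\xi|\le|\eta|/1000$ and $|\eta|\gtrsim\ell$, and satisfies $|\partial_\eta^jH|\lesssim_j|\eta|^{-j}$ for all $j\geq0$. No regularity in $\xi$ is required. By (6), the symbols $\zeta\chi_0$, $Q$ and $\zeta\chi_0q$ are examples.

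**Proposition 6.** *Every mean-flow symbol satisfies*

$$\|\partial_xT_H(u,u)\|_2\lesssim\varepsilon_1^2t^{\beta-3/2}, \tag{18}$$

$$\|T_H(u,\partial_x(u^2))\|_2+\|T_H(u_x,u^2)\|_2\lesssim\varepsilon_1^3t^{\beta-2}. \tag{19}$$

*Proof.* Expand the piece of $H$ where $\lambda/2\le|\eta|\le2\lambda$ in a cosine series in $\eta$. This writes it as $\sum_jb_j(\xi)H_j$, where
$$H_j=\cos\big(\pi j\eta/4\lambda\big)\,\tilde\varphi(\eta/\lambda)\,\varphi(500\xi/\lambda)$$
and $\tilde\varphi$ is an even cutoff supported in $\frac14\le|\cdot|\le4$. The norms $\|b_j\|_\infty$ decay rapidly, and $b_j(D)$ acts on the output. So it suffices to treat the even bumps $H_j$, and then to sum over $\lambda$.

The symbol $\xi H_j$ is odd and has size $\lambda$. Since $\sum\lambda^{1-\alpha}\langle\lambda\rangle^{-3}<\infty$, Lemma 5 gives
$$\|\partial_xT_H(u,u)\|_2\lesssim\varepsilon_1t^{-3/2}R.$$
Since $L\tilde u=Lw+LE_0$, estimate (16) yields
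$$R\lesssim\varepsilon_1t^\beta+t^{3/2}\|\partial_xT_{\zeta\chi_0q}(u,u)\|_2\lesssim\varepsilon_1t^\beta+\varepsilon_1R.$$
Hence $R\lesssim\varepsilon_1t^\beta$, which proves (18).

For (19), write $u^2=T_{1-H'}(u,u)+T_{H'}(u,u)$, where $H'=\chi_0\,(1-\varphi(\eta/C\lambda))$ and $C$ is large. Inserted into $T_{H_j}$, the first part gives an odd trilinear bump of size $\lambda$ at scale $\lambda$, to which Lemma 5 applies. The second part contributes at most a constant times $\|u_{\sim\lambda}\|_\infty\|\partial_xT_{H'}(u,u)\|_2$. Now use (18) for $H'$ and sum over $\lambda$. ∎

## 6. The weighted estimate

**Proposition 7.** $\|U\|_Y+\|Lw\|_Y\lesssim\varepsilon t^\beta$.

*Proof.* **Step 1: the equation for $U$.** The symbol $k=\xi_2-A$ is admissible, and $uv_x=iT_k(u,v)+iT_A(u,v)$. Since $\zeta A$ is antisymmetric and $\partial_1-\partial_2=-2\partial_\eta$, identity (2) gives
$$T_{\zeta A}(u,Lu)=tT_{\Omega Q}(u,u)-iT_{\partial_\eta(\zeta A)}(u,u).$$
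Insert this into (8), and apply (4) to $tT_Q(u,u)$. The terms $itT_{\Omega Q}$ cancel, and we obtain
$$PU+iT_k(u,U)=T_S(u,u)+F_1,\qquad S=\theta-\partial_\eta(\zeta A)+\partial_t(tQ),$$
$$F_1=-iT_{(1-\zeta)A}(u,v)+\tfrac{ia}2tT_{\zeta A}(u,u^2)-tT_Q(u,\partial_x(u^2))+itT_k(u,T_Q(u,u)).$$

The first term of $F_1$ is bounded in $L^2$ by a constant times $\|u\|_X\|\partial_xv_{\lesssim\ell}\|_2$. Since $v=U-tT_Q(u,u)$, estimate (18) gives $\|\partial_xv_{\lesssim\ell}\|_2\lesssim\varepsilon_1t^{\beta-1/2}$. The next two terms are bounded by (19), and the last by (9) and (18). Thus $\|F_1\|_2\lesssim\varepsilon_1^2t^{\beta-1}$.

**Step 2: removing the quadratic source.** Up to a rough bump of size one at scale $\ell$, we have $S=\zeta S_0$, where
$$S_0=\theta-\partial_\eta A+Q_0.$$
Lemma 2(i) disposes of that bump and of $\zeta\chi_eS_0$.

If $\alpha>0$, then (7) gives the cancellation
$$S_0|_{\xi=0}=\theta-\tfrac12+\tfrac\alpha2=0,$$
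so $S_0=O(|\xi/\eta|^\alpha)$ on the support of $\chi_0$. If $\alpha<0$, then $|\Omega|\sim|\xi|^{1-\gamma}$ there. In both cases (6) gives

$$|(\eta\partial_\eta)^j(\chi_0S_0/\Omega)|\lesssim_j|\xi|^{\gamma-1}|\eta|^{-\alpha-\gamma}. \tag{20}$$

Let $\mu=t^{-1/\min(1,a)}$, and define
$$G_0=i\zeta\chi_0\big(1-\varphi(\xi/\mu)\big)\frac{S_0}\Omega,\qquad G_+=i\zeta\chi_+\frac{S_0}\Omega,\qquad G=G_0+G_+,\qquad V=U+T_G(u,u).$$
The function $V$ is real. We need four estimates.

* Lemma 2(ii) applies to $G$ and to $t\partial_tG$, by (20). It also applies to $t\zeta\chi_0\varphi(\xi/\mu)S_0$, because $t|\Omega|\lesssim|\eta|^{\max(\alpha,0)}$ on the support of that symbol.
* For $|\eta|\gtrsim\ell$ we have $\mu^{\gamma-1}|\eta|^{-\alpha-\gamma}\lesssim t$. So $G_0/t$ is a mean-flow symbol, and (19) gives $\|T_{G_0}(u,\partial_x(u^2))\|_2\lesssim\varepsilon_1^3t^{\beta-1}$.
* The pieces of $G_+$ have size $\lambda^{-1-\alpha}$. So (11) gives the same bound for $T_{G_+}(u,\partial_x(u^2))$.
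* Apart from the output multiplier $1-\varphi(\xi/\mu)$, the pieces of $\xi G$ are rough bumps of size $\lambda^{-\alpha}$. So (9) and (11) give the same bound for $T_k(u,T_G(u,u))$.

By (4), we conclude that

$$PV+iT_k(u,V)=F,\qquad\|F\|_Y\lesssim\varepsilon_1^2t^{\beta-1},\qquad\|V-U\|_Y\lesssim\varepsilon_1^2t^\beta. \tag{21}$$

**Step 3: low frequencies.** Let $\Pi=\varphi(D/\ell)$, $V^{lo}=\Pi V$ and $V^{hi}=V-V^{lo}$. By (9),

$$\|T_k(u,V^{lo})\|_2+\|T_k(u,V^{hi})_{\lesssim\ell}\|_2\lesssim\ell\|u\|_X\|V\|_Y\lesssim\varepsilon_1^2t^{\beta-1}. \tag{22}$$

The function $\ell(t)$ decreases, and $\beta-s/2=\sigma>0$. Duhamel's formula therefore gives
$$\big\||\xi|^s\hat V(t)\big\|_{L^2(|\xi|\le2\ell(t))}\lesssim\varepsilon+\varepsilon_1^2\int_{t_0}^t\tau^{\beta-1-s/2}\,d\tau\lesssim\varepsilon t^{\beta-s/2}.$$
So the part of $V$ with $|\xi|\le2\ell$ is $O(\varepsilon t^\beta)$ in $Y$.

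**Step 4: high frequencies.** We have
$$PV^{hi}+iT_k(u,V^{hi})=(1-\Pi)\big(F-iT_k(u,V^{lo})\big)+i\Pi T_k(u,V^{hi})-(\partial_t\Pi)V.$$
The right side is $O_{L^2}(\varepsilon t^{\beta-1})$ by (21), (22) and Step 3. Lemma 1 and Gronwall's inequality give $\|V^{hi}\|_2\lesssim\varepsilon t^\beta$. Now use (21) and (16). ∎

## 7. The asymptotic equation

Let $g(t,\xi)=e^{-it\omega(\xi)}\hat w(t,\xi)$. We know that

$$|g|\lesssim\varepsilon_1,\qquad\|\min(1,|\xi|/\ell)^s\partial_\xi g\|_2\lesssim\varepsilon t^\beta,\qquad\|\langle\xi\rangle^Ng\|_2\lesssim\varepsilon t^\delta. \tag{23}$$

For $x<0$, let $\xi_x>0$ solve $x+t\omega'(\xi_x)=0$. Put
$$\mathcal Mf(x)=\mathbf 1_{x<0}\,(2\pi t|\omega''(\xi_x)|)^{-1/2}e^{i(x\xi_x+t\omega(\xi_x)+\frac\pi4\operatorname{sgn}\alpha)}f(\xi_x).$$
The next lemma is a standard form of stationary phase; compare [IP].

**Lemma 8.** *Let $f\in H^1$ be supported in $[\lambda/2,2\lambda]$, and suppose $h:=t^{-1/2}\lambda^\theta\lesssim\lambda$. Then*
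$$\frac1{2\pi}\int e^{i(x\xi+t\omega(\xi))}f(\xi)\,d\xi=\mathcal Mf(x)+O(h^{3/2}\|f'\|_2).$$

*Proof.* Let $\Phi$ be the phase, and let $\xi_*$ minimize $|\Phi'|$ on $[\lambda/8,8\lambda]$. On this interval $|\Phi''|\sim h^{-2}$. On each side of $\xi_*$, take the primitive of $e^{i\Phi}$ that vanishes at the endpoint. By van der Corput's lemma it is $O(\min(h,h^2/|\xi-\xi_*|))$. Integration by parts gives
$$\int e^{i\Phi}f\,d\xi=f(\xi_*)\int_{\lambda/8}^{8\lambda}e^{i\Phi}\,d\xi+O(h^{3/2}\|f'\|_2).$$
If $f(\xi_*)=0$, then also $\mathcal Mf(x)=0$. Otherwise $\xi_*=\xi_x$, and ordinary stationary phase evaluates the last integral with error $O(h^2/\lambda)$. Finally, $|f(\xi_*)|\lesssim\lambda^{1/2}\|f'\|_2$. ∎

For $\ell\lesssim\lambda\lesssim t^\delta$ we have $h/\lambda\lesssim t^{-\theta/2}$. If $f$ is a smooth localization of $g$ to such a frequency, the error in Lemma 8 is therefore

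$$O\big((\varepsilon+\|g\|_\infty)\,h\,t^{\delta-\sigma}\big). \tag{24}$$

**Proposition 9.** *Let $t_0\le\tau\le t\le\min(2\tau,t_1)$ and $2\tau^{-1/2}\le\rho\le\tau^\delta$. Then*
$$g(t,\rho)=g(\tau,\rho)\exp\big(-ic_\alpha\rho^{2-2\alpha}|g(\tau,\rho)|^2\log(t/\tau)\big)+O(\varepsilon\tau^{-\kappa}).$$

*Proof.* **Step 1: the wave packet.** Fix $h=\tau^{-1/2}\rho^\theta$ and a real $\psi_0\in C_c^\infty(-1,1)$ of integral one. Let
$$p(t,x)=\int e^{i(x\xi+t\omega(\xi))}\psi_0\Big(\frac{\xi-\rho}h\Big)\frac{d\xi}h,\qquad\Gamma(t)=\int u\bar p\,dx.$$
Then $Pp=0$ and $p_x=i\rho p+h\tilde p$. Integration by parts gives $|p|+|\tilde p|\lesssim_j\langle h(x+t\omega'(\rho))\rangle^{-j}$ for all $j$. By (14),

$$h^{-1}\|(E_0+E_+)_{\sim\rho}\|_\infty\lesssim\varepsilon_1^2\big(t^{-1/2}\rho^{-\theta}+h/\rho\big)\lesssim\varepsilon_1^2t^{-\sigma}. \tag{25}$$

Together with (23), this shows that

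$$\Gamma(t)=g(t,\rho)+O(\varepsilon t^{\delta-\sigma}). \tag{26}$$

Let $\psi$ be a cutoff that equals $1$ on $[0.95,1.05]$ and is supported in $[0.9,1.1]$. Put
$$z=\psi(D/\rho)u,\qquad u^h=z+\bar z,\qquad u^e=u-u^h.$$
The spectra of $(u^h)^2$ and $p$ are disjoint. Hence

$$\Gamma'=\frac12\int u^2\,\bar p_x\,dx=\int\Big(u^hu^e+\frac12(u^e)^2\Big)\bar p_x\,dx. \tag{27}$$

Define intervals $I\subset J'\subset J$ by the conditions $|\xi_x-\rho|\le t^\delta h$, $\rho/100$ and $\rho/50$, respectively. For large $t_0$, $I$ lies well inside $J'$. The integral over $x\notin I$ in (27) is $O(\varepsilon_1^2t^{-10})$. Also $|J|\sim t\rho^\alpha$, so $\ell|J|\gtrsim t^\sigma$.

**Step 2: the main wave.** Apply Lemma 8, (24) and (25). They give $\|z\|_\infty\lesssim\varepsilon_1h$, and $z=\mathcal Mg+O(\varepsilon_1ht^{\delta-\sigma})$ on $J$. The phase of $\mathcal M$ has $x$-derivative $\xi_x$, and (23) controls the variation of $g$. So for $x\in I$ and $|y|\le t^\sigma/\rho$,

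$$z(x-y)=e^{-i\rho y}z(x)+O(\varepsilon_1ht^{\delta-\sigma}),\qquad|z(x)|^2=\frac{|g(t,\rho)|^2}{2\pi t|\omega''(\rho)|}+O(\varepsilon_1^2h^2t^{\delta-\sigma}). \tag{28}$$

**Step 3: an elliptic formula for $u^e$.** For $x\in J$ define the multiplier
$$r_x(\xi)=\frac{\varphi(\xi/t^{2\delta})\,(1-\psi(|\xi|/\rho))}{\omega'(\xi)-\omega'(\xi_x)}.$$
It is a sum of $O(\log t)$ rough bumps, at scales $\rho\lesssim\lambda\lesssim t^{2\delta}$ and of sizes $\min(\rho^{-\alpha},\lambda^{-\alpha})$. Evaluate the identity $Lr(D)=r(D)L+ir'(D)$, with $r=r_x$, at the point $x$. Up to a negligible term, this gives

$$tu^e(x)=\big[r_x(D)U_2+r_x(D)U_\infty+ir_x'(D)u+t\,r_x(D)T_q(u,u)\big](x). \tag{29}$$

Call the first term $b(x)$. By Cauchy–Schwarz, $|b|\lesssim\|r_x\|_2\|U_2\|_2\lesssim\varepsilon_1t^{2\beta}$. Also $|r_x|+\rho|\partial r_x/\partial\xi_x|\lesssim\rho^{-\alpha}$. The fundamental theorem of calculus in the parameter $\xi_x$, with Plancherel's theorem, therefore gives
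$$\|b\|_{L^2(J)}\lesssim\varepsilon_1\rho^{-\alpha}t^\beta.$$

The second term in (29) is $O(\varepsilon_1\rho^{-\alpha}t^{\delta-\sigma})$. The third is bounded by a constant times
$$\varepsilon_1\rho^{-\alpha}\sum_\nu\nu^{-1}\min\big(1,(\nu/\rho)^\gamma\big)\min(\nu,\ell)\lesssim\varepsilon_1\rho^{-\alpha}(\ell/\rho)^{2\sigma}.$$
In particular, both are $O(\varepsilon_1\rho^{-1}t^{3\delta-\sigma})$. The fourth term is $O(\varepsilon_1^2\rho^{-\alpha}t^\delta)$. Hence on $J$,

$$|u^e-b/t|\lesssim\varepsilon_1\rho^{-\alpha}t^{\delta-1},\qquad|u^e|\lesssim\varepsilon_1t^{-1/2-\sigma}. \tag{30}$$

**Step 4: the quadratic term in (29).** The symbol $q$ is a constant plus rough bumps at scales $\gtrsim\ell$. By (5), their kernels have mass $O(t^{-5\kappa})$ where $|y|\gtrsim|J|$. Thus (30) gives
$$T_q(u,u)-T_q(u^h,u^h)=T_q(u^e,u+u^h)=O(\varepsilon_1^2t^{\delta-1-5\kappa})\quad\text{on }J'.$$
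This difference is $O(\varepsilon_1^2t^{\delta-1})$ everywhere. Apply (5) also to $r_x$. For $x\in I$, we may then replace $r_x(D)T_q(u,u)$ by $r_x(D)T_q(u^h,u^h)$, with error $O(\varepsilon_1^2\rho^{-\alpha}t^{2\delta-1-5\kappa})$.

On the spectrum of these arguments, $r_x(\xi)q(\xi_1,\xi_2)$ is a rough bump of size $\rho^{-\alpha}$ at scale $\rho$. By (5) and (28), we may replace it by its values at $(\pm\rho,\pm\rho)$, with an error of the same size. We may likewise replace $\xi_x$ by $\rho$.

By (7), the value at $\pm(\rho,\rho)$ is then $c_2\rho^{-\alpha}$, and the value at $\pm(\rho,-\rho)$ is $\frac12c_0\rho^{-\alpha}$, where
$$c_2=\frac1{2(2^\alpha-1)},\qquad c_0=-\frac{\mathbf 1_{\alpha>0}}a.$$
(For $\alpha<0$ we have $r_x(0)=0$.) Therefore on $I$,

$$u^e=\rho^{-\alpha}\big[c_2(z^2+\bar z^2)+c_0|z|^2\big]+b/t+O(\varepsilon_1\rho^{-1}t^{-1-4\kappa}). \tag{31}$$

**Step 5: the equation for $\Gamma$.** We use $\|p_x\|_r\lesssim\rho h^{-1/r}$ for $1\le r\le\infty$. By (30), the term $(u^e)^2$ contributes to (27) at most a constant times
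$$\varepsilon_1^2\rho^{1-2\alpha}\big(t^{2\beta-2}+h^{-1}t^{2\delta-2}\big)\lesssim\varepsilon_1^2t^{2\delta-3/2}\big(\rho^{4\theta-1}+\rho^{3\theta-1}\big)\lesssim\varepsilon_1^2t^{-1-\sigma}.$$

In the term $u^hu^e$ we insert (31). The remainder contributes $O(\varepsilon_1^2t^{-1-4\kappa})$. The term $b/t$ contributes
$$O\big(\varepsilon_1^2\rho^{1-\alpha}h^{1/2}t^{\beta-1}\big)=O(\varepsilon_1^2t^{3\delta-1-\sigma}).$$
The remaining cubic integral may be extended from $I$ to $\mathbb R$. Only $|z|^2z$ has spectrum meeting that of $p$, so this integral equals
$$(c_0+c_2)\rho^{-\alpha}\int|z|^2z\,\bar p_x\,dx.$$
Now use (28), (26), the formula $|\omega''(\rho)|=a\gamma\rho^{\alpha-1}$, and $\int z\bar p_x\,dx=-i\rho\Gamma+O(\varepsilon_1h)$. Since $c_\alpha=(c_0+c_2)/(2\pi a\gamma)$, we obtain
$$\Gamma'=-ic_\alpha\rho^{2-2\alpha}t^{-1}|\Gamma|^2\Gamma+O(\varepsilon_1^2t^{-1-3\kappa}).$$
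As $c_\alpha$ is real, $|\Gamma|$ varies by $O(\varepsilon_1^2\tau^{-3\kappa})$ on $[\tau,t]$. Integrating the equation and using (26) proves the proposition. ∎

## 8. Proof of the theorem

**The $Z$ bound.** Since $w$ is real, it suffices to consider frequencies $\rho>0$. Let $t_\rho=\max(t_0,4\rho^{-2},\rho^{1/\delta})$. If $t\le t_\rho$, one of three cases holds.

* If $t=t_0$, then $|g(t,\rho)|\lesssim\varepsilon\langle\rho\rangle^{-6}$ by the local theory and (15).
* If $\rho\le2\ell$, then (12) and (23) give $|g(t,\rho)-g(t,0)|\lesssim\varepsilon$. Also $|g(t,0)|\lesssim\varepsilon$, by (15) and conservation of $\hat u(t,0)$.
* If $\rho\ge t^\delta$, then (23) gives
$$|g(t,\rho)|^2\le2\|g\|_{L^2(\rho,\infty)}\|\partial_\xi g\|_{L^2(\rho,\infty)}\lesssim\varepsilon^2t^{\delta+\beta}\rho^{-N}\lesssim\varepsilon^2\rho^{-12}.$$

For $t>t_\rho$, sum Proposition 9 over the times $\tau=2^jt_\rho$. The total change of $|g|$ is $O(\varepsilon t_\rho^{-\kappa})=O(\varepsilon\langle\rho\rangle^{-6})$. With (15), this proves $\|w\|_Z+\|u\|_Z\lesssim\varepsilon$.

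**The $X$ bound.** Let $h=t^{-1/2}\lambda^\theta$. For $\ell\le\lambda\le t^\delta$, Lemma 8 and (24) give
$$\|w_\lambda\|_\infty\lesssim\varepsilon h\big(\langle\lambda\rangle^{-6}+t^{\delta-\sigma}\big).$$
For $\lambda<\ell$ we have $\|w_\lambda\|_\infty\lesssim\varepsilon h$. If $h\ge\lambda$, this follows from the $Z$ bound. If $h<\lambda$, it follows from Lemma 8, because the localization $f$ of $g$ satisfies
$$\|f'\|_2\lesssim\varepsilon\big(t^\beta(\ell/\lambda)^s+\lambda^{-1/2}\big)\lesssim\varepsilon\lambda^{-1/2}.$$
Frequencies $\lambda>t^\delta$ are controlled by (23). Summing and using (15) gives $\|u\|_X\lesssim\varepsilon t^{-1/2}$.

Together with (10) and Proposition 7, this proves $\mathcal N\lesssim\varepsilon$. For small $\varepsilon$ the bootstrap closes. So the solution is global and obeys the stated bounds.

**Asymptotics.** By Proposition 9, $|g(t,\rho)|$ converges to a limit $M(\rho)$, with error $O(\varepsilon t^{-\kappa})$ for $t\ge t_\rho$. Hence $g(t,\rho)\exp(ic_\alpha\rho^{2-2\alpha}M^2\log t)$ changes by $O(\varepsilon\tau^{-\kappa/2})$ on each interval $[\tau,2\tau]$ with $\tau\ge t_\rho$. It therefore converges, locally uniformly in $\rho>0$, to a continuous function $W_0$ with $|W_0|=M$. Thus

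$$g(t,\rho)=W_0(\rho)e^{-ic_\alpha\rho^{2-2\alpha}|W_0(\rho)|^2\log t}+O(\varepsilon t^{-\kappa/2}),\qquad t\ge t_\rho. \tag{32}$$

Sum Lemma 8 over $\ell\le\lambda\le t^\delta$. Use the bounds just proved for the other frequencies, and (15) for $u-w$. This gives
$$u=2\operatorname{Re}\mathcal Mg+O(\varepsilon t^{-1/2-\delta}).$$
If $\xi_x\notin[2\ell,t^\delta]$, both $\mathcal Mg$ and the main term in the theorem are $O(\varepsilon t^{-1/2-\delta})$. Otherwise insert (32), and use $x\xi_x+t\omega(\xi_x)=-\alpha t\xi_x^{a}$. This proves the asymptotic formula with $W=e^{i\pi\operatorname{sgn}(\alpha)/4}W_0$.

By (15), $\|w(t)\|_2\to\|u_0\|_2$. Dominated convergence then gives $\|W\|_2^2=\pi\|u_0\|_2^2$.

**General data.** Approximate $u_0$ by Schwartz functions in the norm that defines $\varepsilon$. The corresponding solutions obey the bounds above uniformly. By the local theory, they converge in $L^2$ on bounded time intervals to the solution with data $u_0$, which is therefore global.

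At each fixed time, (8) bounds the profiles $e^{-it\omega}\hat u$ in $H^1_\xi$, so they converge uniformly. The functions $\hat E_j$ converge uniformly as well, because the solutions converge in $H^1$. Hence the $X$ and $Z$ bounds, (15), (23) and Proposition 9 pass to the limit. The proof of the asymptotics used only these facts. ∎

## References

[CCG] A. Castro, D. Córdoba, F. Gancedo, *Singularity formations for a surface wave model*, Nonlinearity 23 (2010).

[EW] M. Ehrnström, Y. Wang, *Enhanced existence time of solutions to the fractional Korteweg–de Vries equation*, SIAM J. Math. Anal. 51 (2019); arXiv:1804.06297.

[GMS] P. Germain, N. Masmoudi, J. Shatah, *Global solutions for the gravity water waves equation in dimension 3*, Ann. of Math. 175 (2012).

[HITW] J. K. Hunter, M. Ifrim, D. Tataru, T. K. Wong, *Long time solutions for a Burgers–Hilbert equation via a modified energy method*, Proc. Amer. Math. Soc. 143 (2015).

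[HN] N. Hayashi, P. I. Naumkin, *Large time asymptotics of solutions to the generalized Benjamin–Ono equation*, Trans. Amer. Math. Soc. 351 (1999).

[HT] V. M. Hur, L. Tao, *Wave breaking for the Whitham equation with fractional dispersion*, Nonlinearity 27 (2014).

[IP] A. D. Ionescu, F. Pusateri, *Nonlinear fractional Schrödinger equations in one dimension*, J. Funct. Anal. 266 (2014).

[IT1] M. Ifrim, D. Tataru, *The lifespan of small data solutions in two dimensional capillary water waves*, Arch. Ration. Mech. Anal. 225 (2017).

[IT2] M. Ifrim, D. Tataru, *Global bounds for the cubic nonlinear Schrödinger equation (NLS) in one space dimension*, Nonlinearity 28 (2015).

[IT3] M. Ifrim, D. Tataru, *Well-posedness and dispersive decay of small data solutions for the Benjamin–Ono equation*, arXiv:1701.08476.

[KS] C. Klein, J.-C. Saut, *A numerical approach to blow-up issues for dispersive perturbations of Burgers' equation*, arXiv:1401.1390.

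[LPS] F. Linares, D. Pilod, J.-C. Saut, *Dispersive perturbations of Burgers and hyperbolic equations I: local theory*, SIAM J. Math. Anal. 46 (2014); arXiv:1302.7146.

[MPV1] L. Molinet, D. Pilod, S. Vento, *On well-posedness for some dispersive perturbations of Burgers' equation*, Ann. Inst. H. Poincaré Anal. Non Linéaire 35 (2018).

[MPV2] L. Molinet, D. Pilod, S. Vento, *Low regularity well-posedness of nonlocal dispersive perturbations of Burgers' equation*, arXiv:2506.17801.

[SW1] J.-C. Saut, Y. Wang, *Long time behavior of the fractional Korteweg–de Vries equation with cubic nonlinearity*, arXiv:2003.05910.

[SW2] J.-C. Saut, Y. Wang, *Global dynamics of small solutions to the modified fractional Korteweg–de Vries and nonlinear Schrödinger equations*, Comm. Partial Differential Equations 46 (2021).
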